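\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{fact}{Fact}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\overline{\mathbb{F}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\vu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\Cat}{\operatorname{Cat}}
\newcommand{\tr}{\operatorname{tr}}

\title{Learning longer sums of powers of low-degree polynomials}
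\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f=c_1Q_1^m+\dots+c_sQ_s^m$, where the $Q_i$ are $n$-variate forms of degree $t\ge2$, and let $d=tm$. Garg, Kayal and Saha recover non-degenerate $Q_i$ from $f$ for $s$ up to $n^{m/(1100t)}$. Their algorithm needs $n\ge d^2$ and $t=O(\sqrt{\log d/\log\log d})$, and its running time is polynomial in $s^t$. For large constants $t$ and $m$, Bafna, Hsieh, Kothari and Xu reach about $n^{2m/15}$ summands, for both generic and random $Q_i$. We improve both results.

In the \emph{non-degenerate} case, over any large field of characteristic zero or greater than $d$, we handle $\Omega(n^{\gamma})$ summands for constant $t$ and $m\ge3$. Here $\gamma>\lfloor m^2/4\rfloor/m$ always, and $\gamma\approx0.343m$ for quadratics. This is the largest exponent allowed by the direct sum condition of Garg, Kayal and Saha. For growing parameters, with $t\le(\log n)/100$ and $m\ge64$, we handle $s\le\min(n^{m/5},2^{n^{1/100}})$ and compute black boxes for the $Q_i$ in time $\mathrm{poly}(n,d,s)$.

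In the \emph{Gaussian} case, with $c_i=1$ and constant $t,m$, we handle $s\le n^{t\lfloor(m-1)/2\rfloor-\epsilon}$ in polynomial time, to any accuracy and under inverse polynomial noise. The exponent is thus proportional to $d$ instead of $d/t$. In particular, a sum of $n^{2-\epsilon}$ cubes of random quadratics can be decomposed, whereas the previous bound was below $n$. For random inputs, this answers two questions of Bafna et al., one of them up to the factor $n^\epsilon$.
\end{abstract}

\tableofcontents

\section{Introduction}

An arithmetic circuit builds a polynomial from variables and constants by additions and multiplications. The \emph{reconstruction} problem asks for a small circuit, given the polynomial. Finding a smallest one is NP-hard already for sums of cubes of linear forms \cite{Shi16}. Typical inputs are much easier. For constant $m$, Jennrich's algorithm decomposes a generic sum of $\Omega(n^{\lfloor(m-1)/2\rfloor})$ $m$-th powers of linear forms in polynomial time \cite{LRA93,BCMV14}.

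Garg, Kayal and Saha \cite{GKS20} obtained such an algorithm for powers of forms of degree $t>1$ by turning a circuit lower bound into a learning algorithm. Bafna, Hsieh, Kothari and Xu \cite{BHKX22} then increased the number of summands. Both bounds get worse as $t$ grows, although a form of degree $t$ has about $n^t$ coefficients. This paper determines how many summands the direct sum condition of \cite{GKS20} permits, and gives an algorithm attaining that number. It then shows that for random real forms, one can get essentially the bound of Jennrich's algorithm with $n^t$ in place of $n$.

\subsection{The model and our results}

A homogeneous $\Sigma\wedge\Sigma\Pi^{[t]}(s)$ circuit is an expression
\begin{equation}\label{eq:f}
f=c_1Q_1^m+\dots+c_sQ_s^m,
\end{equation}
with $c_i\in\F^\times$ and with forms $Q_i\in\F[x_1,\dots,x_n]$ of degree $t$. Throughout, $t\ge2$, $m\ge3$ and $d=tm$. Algorithms are given $t,m,s$, and logarithms are to base two. Over a general field we count field operations and queries, and we assume, as \cite{GKS20} do, that univariate polynomials can be factored in randomized polynomial time. Put
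\[
\gamma(t,m):=\max\Big\{\frac{tk(m-k)}{tm-k}\ :\ k\in\mathbb{Z}_{\ge1},\ \ k(t-1)<t(m-k)\Big\}.
\]
The choice $k=\lfloor m/2\rfloor$ shows that $\gamma(t,m)>\lfloor m^2/4\rfloor/m$. For $t=2$, the best choice is $k\approx(2-\sqrt2)m$, and $\gamma(2,m)/m\to6-4\sqrt2>0.343$.

\begin{theorem}[Learning non-degenerate sums of powers]\label{thm:main}
Let $\F$ have characteristic zero or greater than $d$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] \emph{Constant degree:} $t,m$ are constants, $n$ is large, $|\F|\ge n^{2m}$ and $s\le c\cdot n^{\gamma(t,m)}$, for a suitable constant $c=c(t,m)>0$.
\item[(b)] \emph{Growing degree:} $t\le(\log n)/100$, $m\ge64$, $|\F|\ge d^2(ns)^4$ and $s\le\min(n^{m/5},2^{n^{1/100}})$.
\end{enumerate}
Given black-box access to a non-degenerate circuit \eqref{eq:f}, a randomized algorithm computes, with probability $1-O(1/n)$, black boxes for non-zero scalar multiples of $Q_1,\dots,Q_s$ in some order. The algorithm, and each query to its output, take time $n^{O(m)}$ in case (a) and $\mathrm{poly}(n,d,s)$ in case (b). The constants in these exponents are absolute.

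Moreover, if the coefficients of the $Q_i$ are drawn independently and uniformly from any finite set of at least the size required of $\F$, then the circuit is non-degenerate with probability $1-O(1/n)$.
\end{theorem}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item \emph{Non-degeneracy.} The conditions are in Definition \ref{def:nd}. They differ from those of \cite{GKS20}, but they too are explicit rank conditions that hold outside a hypersurface.
\item \emph{Explicit output.} Interpolation gives the coefficients of the $Q_i$. If they have $\sigma$ monomials in total, then sparse interpolation \cite{KS01}, used as in \cite{GKS20}, gives total time $\mathrm{poly}(n,d,\sigma)$ in case (b). The bound in \cite{GKS20} is $\mathrm{poly}(n,\sigma,s^t)$.
\item \emph{Range of parameters.} Theorem 1 of \cite{GKS20} assumes $n\ge d^2$, $2\le t\le\sqrt{\log d/(10\log\log d)}$, $s\le\min(n^{m/(1100t)},2^{n^{1/(30t^2)}})$, $|\F|\ge(ns)^{150t}$, and characteristic zero or greater than $2d$. Case (b) contains this whole range.
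\item \emph{The exponent $\gamma$ is tight for the direct sum condition.} The first condition of \cite{GKS20} takes derivatives of order $k<m$ and projects to $p$ variables $\y$. Put $D=k(t-1)$ and $E=t(m-k)$, and let $G_i$ be the projection of $Q_i$. The condition asks that the projected derivatives span the direct sum of the spaces $G_i^{m-k}\F[\y]_D$. For $s\ge2$ this forces $D<E$, since otherwise two of the spaces share a multiple of $(G_1G_2)^{m-k}$. Counting dimensions then gives $s=O(\min(n^k/p^D,p^E))=O(n^{\gamma(t,m)})$, for any $k$ and $p$.
\end{enumerate}

For random real coefficients we go far past this limit. Below, $\|\cdot\|$ is the Euclidean norm of the coefficient vector.

\begin{theorem}[Learning Gaussian sums of powers]\label{thm:random}
Fix $t\ge2$, $m\ge3$ and $\epsilon>0$. There are a constant $K$ and a randomized algorithm with the following property. Let $f=Q_1^m+\dots+Q_s^m$ with
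\[
s\le n^{t\lfloor(m-1)/2\rfloor-\epsilon}.
\]
Suppose that the coefficients of the multilinear monomials in the $Q_i$ are independent standard Gaussians, and that the other coefficients are arbitrary reals in $[-n,n]$. Given $\eta\in(0,1)$ and the coefficients of a form $\hat f$ with $\|\hat f-f\|\le\eta n^{-K}$, the algorithm runs in time $\mathrm{poly}(n,\log(1/\eta))$. With probability $1-o(1)$, it outputs $Q_1,\dots,Q_s$ to within distance $\eta$, up to order and, if $m$ is even, up to signs.
\end{theorem}

This covers the model of \cite{BHKX22} in which all coefficients are Gaussian. The table compares the exponents of $n$ in the bounds on $s$, ignoring lower order terms.

\begin{center}
\begin{tabular}{l|cccc}
 & \cite{GKS20} & \cite{BHKX22} & Theorem \ref{thm:main} & Theorem \ref{thm:random}\\
 & generic & generic, Gaussian & generic & Gaussian\\ \hline
$t=2$, $m=3$ & -- & $1$ & $4/5$ & $2$\\
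$t=2$, $m=6$ & -- & $2$ & $2$ & $4$\\
$t=2$, $m=9$ & -- & $2$ & $40/13$ & $8$\\
$t=2$, $m$ large & $m/2200$ & $2m/9$ & $0.343m$ & $m$\\
$t$ and $m$ large & $m/(1100t)$ & $2m/15$ & $m/4$ & $tm/2$
\end{tabular}
\end{center}

Theorem \ref{thm:random} improves the exponent of \cite{BHKX22} for every $(t,m)$. Theorem \ref{thm:main} does so except in the first two rows: it ties at $(2,6)$ and is weaker at $(2,3)$.

Bafna et al.\ asked whether $n^2$ cubes of quadratics can be handled, or whether hardness already sets in at $\omega(n)$. They also asked whether $s$ can be as large as $n^{\phi(t)m}$ with $\phi(t)\to\infty$. For Gaussian inputs, Theorem \ref{thm:random} answers the first question up to a factor $n^\epsilon$, and answers the second affirmatively. Both remain open for generic inputs.

\subsection{Techniques}

\subsubsection{From projected partial derivatives to the terms}

As in \cite{GKS20}, we take derivatives of order $k$ and restrict them to a small subspace. This reveals the restriction of $V=\langle Q_1^{e},\dots,Q_s^{e}\rangle$, where $e=m-k$. At this point \cite{GKS20} project a second time, which costs a factor of order $t$ in the exponent. The algorithm of \cite{BHKX22} uses $e=m/3$ in order to reduce to a tensor of order three.

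We first glue the restrictions together and obtain black boxes for a basis of $V$ in all $n$ variables. We then split $V$ by means of the differential equation
\[
Q\cdot\partial_u(Q^e)=e\,(\partial_uQ)\cdot Q^e .
\]
For generic inputs, these $s$ equations span all relations of their degree between $V$ and $\partial_uV$. An eigenvector computation therefore finds the $Q_i^e$. This step can use more variables than the first, so it costs nothing in the exponent. To prove that the required rank conditions hold generically, we replace the combinatorial designs of \cite{GKS20} by a tensor product construction and an argument of Nenashev \cite{Nen17}. For constant degree, both lose only constant factors.

\subsubsection{From rank to spectral norm}

A multilinear coefficient of $Q^m$ is a sum over the partitions of $d$ variables into blocks of size $t$. Arrange these coefficients in a matrix. The partitions with a block that meets both the row and the column variables give the matrix large rank, and this is what limits Theorem \ref{thm:main}. For Gaussian $Q$, the same partitions contribute little to the \emph{spectral norm}. We use this to approximate every $Q_i$ with relative error $n^{-c}$, for a small $c>0$.

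That error is too large for a joint refinement of all the terms, for which our analysis needs error below $1/\sqrt s$. So we first refine each term separately, treating the others as noise. This reduces the error to about $\sqrt{s/n^{t(m-1)}}$, which is below $1/\sqrt s$ when $s<n^{t(m-1)/2}$.

\subsubsection{Non-degeneracy conditions}

\textbf{Notations.} We write $\F[\y]_j$ for the forms of degree $j$ in $\y$, and $h_p(j)=\binom{p+j-1}{j}$ for the dimension of this space when $|\y|=p$. The conditions depend on integers $1\le k\le m-2$ and $2\le p,p'<n$, which are chosen in Section \ref{sec:par}. Put
\[
e=m-k,\qquad D=k(t-1),\qquad E=te,\qquad B=h_n(k)+s^2h_{p'}(t).
\]
Let $|\y|=p$, $\w=(\y,z)$ and $|\y'|=p'$. For linear maps $L:\K^{p+1}\to\K^n$ and $L':\K^{p'}\to\K^n$ and a vector $u\in\K^n$, set
\[
G_i(\w)=Q_i(L\w),\qquad G_i'(\y')=Q_i(L'\y'),\qquad A_i(\y')=(\partial_uQ_i)(L'\y').
\]
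Split $Q_i(\x+L\w)$ into its homogeneous parts in $\x$ and expand the $m$-th power. Every product of $\x$-degree $k$ has at least $e$ factors equal to $G_i$. So the part of $\x$-degree $k$ is
\[
G_i^e\sum_{|\alpha|=k}\x^\alpha H_{i,\alpha}(\w),
\]
where $H_{i,\alpha}$ is a form of degree $D$ whose coefficients are polynomials in those of $Q_i$ and $L$.

\begin{definition}[Non-degeneracy]\label{def:nd}
The circuit \eqref{eq:f} is \emph{non-degenerate} if some $L,L',u$ satisfy the following.
\begin{enumerate}
\item The tuples $(H_{1,\alpha},\dots,H_{s,\alpha})$, for $|\alpha|=k$, span $(\K[\w]_D)^s$.
\item If $\sum_ia_i(\y)\,G_i(\y,0)^e=0$ with $a_i\in\K[\y]_D$, then all $a_i$ are zero.
\item The solutions $(a_i,b_i)_{i\le s}\in(\K[\y']_t\oplus\K[\y']_{t-1})^s$ of $\sum_i(G_i')^{e-1}(e\,a_iA_i-b_iG_i')=0$ form a space of dimension $s$.
\item $A_iG_j'\ne A_jG_i'$ whenever $i\ne j$.
\end{enumerate}
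\end{definition}

\subsection{Mixtures of Gaussians}

Let $Y$ be drawn from the uniform mixture of $\mathcal N(0,\Sigma_1),\dots,\mathcal N(0,\Sigma_s)$, and let $Q_i=\frac12\x^T\Sigma_i\x$. Then $\Ex\langle\x,Y\rangle^6=\frac{120}{s}\sum_iQ_i^3$. This connection, used in \cite{GHK15,GKS20,BHKX22}, gives the following.

\begin{corollary}
Let $s\le n^{2-\epsilon}$. Suppose that the entries of the $\Sigma_i$ above the diagonal are independent standard Gaussians, and that the diagonal entries are arbitrary in $[3\sqrt n,n]$. With probability $1-o(1)$, the $\Sigma_i$ are positive definite and can be learnt to accuracy $\eta$ from the empirical sixth moments of $\mathrm{poly}(n/\eta)$ samples, in time $\mathrm{poly}(n/\eta)$.
\end{corollary}

\begin{proof}
Each off-diagonal part has spectral norm below $3\sqrt n$, except with exponentially small probability. By Chebyshev's inequality, $\mathrm{poly}(n/\eta)$ samples give $\sum_iQ_i^3$ to the accuracy that Theorem \ref{thm:random} requires.
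\end{proof}

\subsection{Related work}

\textbf{Generic and random sums of powers.} Ge, Huang and Kakade \cite{GHK15} handle about $\sqrt n$ cubes of quadratics, given also the sum of their squares. The best previous bounds we know are those of \cite{BHKX22}. They hold over the reals when $3\mid m$. Up to logarithmic factors they are $n$ for $(t,m)=(2,3)$, $n^2$ for $(2,6)$, and $n^{2tm/(3(5t-4))}$ for $m\ge9$. Given the sums of squares and of cubes, Taveira Blomenhofer \cite{TB23} recovers $n-1$ forms on an open set of real inputs, and reports numerical evidence for $\Theta(n^2)$. Chandra et al.\ \cite{CGKMS24} develop a noise-tolerant version of the framework of \cite{GKS20}, under assumptions on singular values.

\medskip\noindent\textbf{The worst case.} Kaplan, Shpilka and Tal \cite{KST26} give deterministic proper reconstruction with no genericity assumption when $m>(s+1)^4t$. This is a different regime, with far fewer summands.

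\medskip\noindent\textbf{Ideas used here.} Projected partial derivatives, and the matching of restrictions along a common hyperplane, are from \cite{GKS20}. Our divisibility step is a variant of their multi-gcd step and of the span finding step of \cite{BHKX22}. Lemma \ref{lem:nen} is Nenashev's argument \cite{Nen17}, which was applied to identifiability in \cite{TBCMO} and extended to invariant families in \cite{TBC}. Lemma \ref{lem:alias} is the argument behind Walker's alias method \cite{Wal77}. Gaussian contractions \cite{MSS16,HSSS16} and local refinement of a spectral estimate \cite{AGJ15} are standard in tensor decomposition. Lemma \ref{lem:gram} follows the decoupling method for matrices with independent columns \cite{Ver12}.

\subsection{Roadmap of the paper}

Sections \ref{sec:generic} and \ref{sec:random} prove Theorems \ref{thm:main} and \ref{thm:random}. They are independent, and each has its own notation. Section \ref{sec:open} lists open problems. The technical statements are proved in Appendices \ref{app:generic} and \ref{app:random}.

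\section{Learning non-degenerate sums of powers}\label{sec:generic}

\subsection{The algorithm}

Random choices are uniform in a finite set $\cS\subseteq\F$. Let $V=\langle Q_1^e,\dots,Q_s^e\rangle$. Write $L=(L_0,b)$, where $b$ is the column belonging to $z$.

\begin{algorithm}[h]
\caption{Learning a non-degenerate circuit}\label{alg:generic}
\begin{enumerate}
\item Pick $L$ at random. Let $U_L$ be the span of the coefficients of the monomials $\x^\alpha$, $|\alpha|=k$, in $f(\x+L\w)$. Compute $V_L=\{g:z^Dg\in U_L\}$.
\item Choose a basis $\bar v_1,\dots,\bar v_s$ of $V_L|_{z=0}$. By repeating Step 1 with the same $L_0$ and other columns $b$, obtain black boxes for the $v_l\in V$ with $v_l\circ L_0=\bar v_l$.
\item Pick $L',u$ at random. Compute the space $\mathcal R$ of all $(a_l,b_l)_{l\le s}\in(\F[\y']_t\oplus\F[\y']_{t-1})^s$ with
\[
\textstyle\sum_l a_l\cdot(\partial_uv_l)\circ L'=\sum_lb_l\cdot v_l\circ L'.
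\]
Pick a random point $y_0$. Define $\varphi,\psi:\mathcal R\to V$ by $\varphi=\sum_la_l(y_0)v_l$ and $\psi=\sum_lb_l(y_0)v_l$. Find the eigenvectors of $\psi\varphi^{-1}$.
\item Output black boxes for the $e$-th roots of the eigenvectors, suitably scaled.
\end{enumerate}
\end{algorithm}

\begin{proposition}\label{prop:alg}
Suppose the characteristic is zero or greater than $d$. On a non-degenerate circuit, Algorithm \ref{alg:generic} outputs black boxes for non-zero multiples of the $Q_i$ with probability $1-O(d^2B/|\cS|)$. The algorithm and each later query take time $\mathrm{poly}(n,d,B)$.
\end{proposition}

\subsection{Analysis of the algorithm}\label{sec:analysis}

We prove Proposition \ref{prop:alg}. All linear algebra on black boxes uses the following standard consequence of the Schwartz--Zippel lemma.

\begin{fact}\label{fact:dep}
Evaluate $r$ polynomials of degree at most $d$ at $r$ random points. Except with probability $rd/|\cS|$, the evaluation vectors have the same linear dependencies as the polynomials.
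\end{fact}

In Condition 3, each index $i$ contributes at least one dimension of solutions. So each of Conditions 1--3 is a lower bound on a rank, and is witnessed by a minor. These minors have size at most $2B$, because Condition 1 implies $sh_{p+1}(D)\le h_n(k)$. Their entries have degree $O(d)$ in $L,L',u$ and the coefficients of the $Q_i$. Condition 4 is witnessed by fewer than $s^2$ coefficients, each of degree $O(t)$. Hence \emph{each condition, where it holds, is witnessed by the non-vanishing of a polynomial of degree $O(dB)$}. In particular, for a non-degenerate circuit, random $L,L',u$ satisfy all four conditions with probability $1-O(dB/|\cS|)$.

\subsubsection*{Step 1: The restriction of $V$}

\begin{proposition}\label{prop:local}
If $L$ satisfies Conditions 1 and 2, then $V_L=\{v\circ L:v\in V\}$, $\dim V=s$, and the map $v\mapsto v\circ L_0$ is injective on $V$.
\end{proposition}

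\begin{proof}
The coefficient of $\x^\alpha$ in $f(\x+L\w)$ is $g_\alpha=\sum_ic_iG_i^eH_{i,\alpha}$. By Condition 1, $U_L=\sum_iG_i^e\,\F[\w]_D$. So every $G_i^e$ lies in $V_L$.

Multiplying by a power of $y_1$ shows that Condition 2 also holds in every degree $j\le D$. The case $j=0$ gives the last two claims. Now suppose that $z^j$ divides $\sum_ia_iG_i^e$, where $a_i\in\F[\w]_j$ and $1\le j\le D$. Setting $z=0$ shows that $z$ divides every $a_i$. Divide by $z$ and repeat. We find that each $a_i$ is a scalar multiple of $z^j$. The case $j=D$ gives $V_L\subseteq\langle G_1^e,\dots,G_s^e\rangle$.
\end{proof}

To evaluate all the $g_\alpha$ at a point $\w$, extract the part of degree $k$ of $f(\x+L\w)$ by univariate interpolation, and interpolate this form in $\x$ from $h_n(k)$ points. Interpolation in $z$ then gives black boxes for the quotient and the remainder of $g_\alpha$ on division by $z^D$. Fact \ref{fact:dep} finds the dependencies among the remainders. The corresponding combinations of the quotients span $V_L$. No polynomial of large degree is written out, and the time is $\mathrm{poly}(n,d,B)$.

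\subsubsection*{Step 2: Gluing the restrictions}

By Proposition \ref{prop:local}, the $v_l$ are well defined and form a basis of $V$. Call $b'\in\F^n$ \emph{good} if $(L_0,b')$ satisfies Conditions 1 and 2. For good $b'$, the space $V_{(L_0,b')}$ has exactly one element that restricts to $\bar v_l$ at $z=0$, namely $v_l(L_0\y+zb')$. We find it by Fact \ref{fact:dep}. Its value at $(\y,z)=(0,1)$ is $v_l(b')$.

Since $b$ is good, the points that are not good lie on a hypersurface of degree $O(dB)$. To evaluate $v_l$ at an arbitrary point $a$, pick $b''$ at random. With probability $1-O(d^2B/|\cS|)$, the points $a+\tau b''$ for $\tau=1,\dots,E+1$ are all good, and all uses of Fact \ref{fact:dep} succeed. Interpolation in $\tau$ then gives $v_l(a)$. Taking the majority of independent runs makes the total error over all calls negligible.

\subsubsection*{Steps 3--4: Recovering the terms}

Interpolation along $u$ gives black boxes for the $\partial_uv_l$, so Fact \ref{fact:dep} computes $\mathcal R$. View $\mathcal R$ as a subspace of $V\otimes(\F[\y']_t\oplus\F[\y']_{t-1})$. This subspace does not depend on the basis of $V$. In the basis $Q_1^e,\dots,Q_s^e$, it is the solution space in Condition 3. That condition forces $G'_i\ne0$, since otherwise the index $i$ would contribute more than one dimension (recall that $e\ge2$). Therefore $\mathcal R$ has the basis
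\[
Q_i^e\otimes(G_i',\,eA_i),\qquad i=1,\dots,s.
\]
The maps $\varphi$ and $\psi$ send the $i$-th basis element to $G_i'(y_0)Q_i^e$ and $eA_i(y_0)Q_i^e$. By Condition 4, except with probability $O(s^2t/|\cS|)$, all $G_i'(y_0)$ are non-zero and the ratios $eA_i(y_0)/G_i'(y_0)$ are distinct. Then $\psi\varphi^{-1}$ has $s$ distinct eigenvalues in $\F$, and its eigenvectors are the multiples of the $Q_i^e$.

Let $P$ be a non-zero multiple of $Q_i^e$. Find $a_0$ with $P(a_0)\ne0$ by random sampling. For any point $a$, interpolate the polynomial $P(a_0+\tau a)/P(a_0)$ in $\tau$. As $e\neq 0$ in $\F$, it has a unique power series $e$-th root with constant term $1$, which can be computed term by term. This root is $Q_i(a_0+\tau a)/Q_i(a_0)$, and its coefficient of $\tau^t$ is $Q_i(a)/Q_i(a_0)$. This proves Proposition \ref{prop:alg}. \qed

\subsection{Almost all circuits are non-degenerate}

Call a set $\cM$ of $\w$-monomials of degree $t-1$ \emph{generating} if every $\w$-monomial of degree $D$ is a product of $k$ members of $\cM$. Call $(k,p,p')$ \emph{admissible} if there are a generating set $\cM$ and a positive integer $q$ such that
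\begin{align}
&p+1+q|\cM|\le n\quad\text{and}\quad s\le h_q(k),\label{A1}\\
&s+h_p(D)\le h_p(D+E)/h_p(D),\label{A2}\\
&2s+4h_{p'}(t)\le h_{p'}(E+t-1)/h_{p'}(t).\label{A3}
\end{align}

\begin{proposition}\label{prop:generic}
Suppose the characteristic is zero or greater than $d$, and $(k,p,p')$ is admissible. If the coefficients of the $Q_i$ are independent and uniform in $\cS$, then the circuit is non-degenerate with probability $1-O(dB/|\cS|)$.
\end{proposition}

We use the following form of Nenashev's argument, proved in Appendix \ref{app:generic}.

\begin{lemma}\label{lem:nen}
Let $|\y|=p$, and let the characteristic be zero or greater than $j$. Let $\Theta$ be a finite direct sum of spaces of forms in $\y$. For $\theta\in\Theta$, let $R(\theta)\subseteq\K[\y]_j$ be the image of a linear map that depends polynomially on $\theta$. Suppose that $R(g\theta)=gR(\theta)$ for all $g\in\mathrm{GL}_p(\K)$, and let $r=\max_\theta\dim R(\theta)\ge1$. If $(s+r)r\le h_p(j)$, then $\dim\sum_{i\le s}R(\theta_i)=sr$ for generic $\theta_1,\dots,\theta_s$.
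\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
It suffices to satisfy each condition separately, by some choice of $Q_1,\dots,Q_s,L,L',u$ over $\K$. The product of the witnesses from Section \ref{sec:analysis} is then a non-zero polynomial of degree $O(dB)$, and the Schwartz--Zippel lemma applies.

\emph{Condition 1.} By \eqref{A1}, we can choose among the $n$ variables a copy of $\w$ and, disjoint from it and from each other, a $q$-tuple $\x_\mu$ for each $\mu\in\cM$. Let $L$ be the inclusion of the $\w$-coordinates. The $k$-th powers of linear forms span all forms of degree $k$. So there are $q$-variate linear forms $\ell_1,\dots,\ell_s$ whose $k$-th powers are linearly independent. Take
\[
Q_i=z^t+\sum_{\mu\in\cM}\ell_i(\x_\mu)\,\mu(\w).
\]
Evaluate $\sum_\alpha\x^\alpha H_{i,\alpha}$ at the point with $\x_\mu=\lambda_\mu\zeta$ and all other coordinates zero, where $\lambda_\mu\in\K$ and $\zeta\in\K^q$. This shows that the span in Condition 1 contains
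\[
\binom mk\,\big(\ell_1(\zeta)^k,\dots,\ell_s(\zeta)^k\big)\otimes\Big(\sum_\mu\lambda_\mu\mu\Big)^k\ \in\ \K^s\otimes\K[\w]_D .
\]
As $\zeta$ varies, the first factors span $\K^s$. As $\lambda$ varies, the second factors span all products of $k$ members of $\cM$, and hence $\K[\w]_D$. The binomial and multinomial coefficients involved are non-zero in $\F$. So Condition 1 holds.

\emph{Condition 2.} Apply Lemma \ref{lem:nen} to $R(G)=G^e\,\K[\y]_D$, for $G\in\K[\y]_t$. Here $r=h_p(D)$ and $j=D+E\le d$, and the hypothesis is \eqref{A2}. Let the $Q_i$ be generic forms in $\y$, and let $L$ be the inclusion.

\emph{Conditions 3 and 4.} For forms $G,A$ in $\y'$ of degrees $t$ and $t-1$, let
\[
R(G,A)=G^{e-1}\big(A\,\K[\y']_t+G\,\K[\y']_{t-1}\big).
\]
The largest dimension of this space is $r=h_{p'}(t)+h_{p'}(t-1)-1\le2h_{p'}(t)$, attained when $G$ and $A$ are coprime. By \eqref{A3}, Lemma \ref{lem:nen} applies with $j=E+t-1\le d$. So for generic pairs $(G_i',A_i)$ the system in Condition 3 has rank $sr$, and its solution space has dimension $s$. Generic pairs also satisfy Condition 4. To realize them, take $Q_i=G_i'(\y')+xA_i(\y')$ for one more variable $x$. Let $L'$ be the inclusion, and let $u$ be the direction of $x$.
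\end{proof}

\subsection{Setting of parameters}\label{sec:par}

When $t$ grows, we need a generating set much smaller than the set of all monomials of degree $t-1$. The next two statements are proved in Appendix \ref{app:generic}.

\begin{lemma}\label{lem:alias}
Split the variables into $k+1$ groups. Every monomial of degree $k\tau$ is a product of $k$ monomials of degree $\tau$, each involving at most two groups.
\end{lemma}

\begin{proposition}\label{prop:par}
In the two cases of Theorem \ref{thm:main}, the following choices are admissible.
\begin{enumerate}
\item[(a)] Let $k$ attain $\gamma(t,m)$, and let $p=\lfloor n^{k/(d-k)}\rfloor$ and $p'=p^2$. Then $B=O(n^{2m-2})$.
\item[(b)] Let $k=2\max(1,\lceil\log_ns\rceil)$, $\rho=\lceil n^{0.4/t}\rceil$ and $p=p'=3\rho kt$. Then $B\le2(ns)^3$.
\end{enumerate}
\end{proposition}

Theorem \ref{thm:main} follows from Propositions \ref{prop:alg}, \ref{prop:generic} and \ref{prop:par}.

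\section{Learning Gaussian sums of powers}\label{sec:random}

We now prove Theorem \ref{thm:random}. Constants may depend on $t,m,\epsilon$, and we may assume $\epsilon<1$. Put $r=\lfloor(m-1)/2\rfloor$ and $N=\binom nt$, so that $s=O(N^rn^{-\epsilon})$. For a matrix, $\|\cdot\|$ is the spectral norm.

\subsection{The algorithm}

Let $\cA=\R[\x]/(x_1^2,\dots,x_n^2)$. We identify its part $\cA_j$ of degree $j$ with the vectors indexed by $j$-subsets of $[n]$. In degrees at most $d$, the Cauchy--Schwarz inequality gives $\|HH'\|=O(\|H\|\|H'\|)$. For $H\in\cA_l$, let $\Cat_j(H)$ be the matrix indexed by $j$-sets $A$ and $(l-j)$-sets $\Lambda$ whose entry is $H_{A\cup\Lambda}$ if $A\cap\Lambda=\emptyset$, and zero otherwise.

Let $\xi_{i,S}$ be the coefficient of $\prod_{j\in S}x_j$ in $Q_i$. Let $P_i\in\cA_t$ be the image of $Q_i/\sqrt N$, and let $F=\sum_iP_i^m$ be the image of $f/N^{m/2}$. Write $\pi\vdash A$ if $\pi$ is a partition of $A$ into blocks of size $t$, and set
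\[
\xi_{i,\pi}=\prod_{S\in\pi}\xi_{i,S},\qquad \Xi_i(A)=\sum_{\pi\vdash A}\xi_{i,\pi}.
\]
The coefficient of $P_i^l$ at $A$ is $l!\,N^{-l/2}\,\Xi_i(A)$. We will often use that the $\xi_{i,\pi}$, for distinct pairs $(i,\pi)$ with $\pi$ non-empty, are orthonormal and have mean zero.

Split $[n]=X\sqcup Y\sqcup Z$ with $|Y|=|Z|=\nu:=\lceil n^{1-\epsilon/(2tr)}\rceil$. Let $A\subseteq X$, $B\subseteq Y$ and $C\subseteq Z$ range over the sets of sizes $tr$, $tr$ and $t(m-2r)$. Let $N_X,N_Y,N_Z$ be the numbers of such sets. Then $s/N_X\le s/N_Y=O(n^{-\epsilon/2})$. From $F$ we can read off the tensor
\[
T_{ABC}=(N_XN_YN_Z)^{-1/2}\sum_i\Xi_i(A\cup B\cup C).
\]
Let $T^X$ be its flattening with rows $A$ and columns $(B,C)$, and let $T^Y$ be the one with rows $B$ and columns $(A,C)$. Let $\kappa$ be the number of partitions $\pi\vdash A$, which is a constant.

\begin{algorithm}[h]
\caption{Learning a Gaussian sum of powers}\label{alg:random}
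\begin{enumerate}
\item Compute the projectors $\hat\Pi_X,\hat\Pi_Y$ onto the top $s$ left singular vectors of $T^X,T^Y$.
\item Repeat the following $n^{O(1)}$ times. Draw a standard Gaussian $g\in\R^{N_Z}$ and put $M_{AB}=\sum_Cg_CT_{ABC}$. If the two largest singular values of $\hat\Pi_XM\hat\Pi_Y/\kappa$ differ by at least $1$, record its top left singular vector. At the end, keep a maximal family of recorded vectors whose pairwise inner products lie in $[-\frac12,\frac12]$.
\item For each kept vector $\hat\va$, let $\tilde P\in\cA_t$ be the top left singular vector of $\Cat_t(\hat\va)$. If $m$ is odd, choose its sign so that $\langle F,\tilde P^m\rangle>0$.
\item Starting from each $\tilde P$, run gradient descent on $P\mapsto\|F-P^m\|^2$.
\item Starting from the resulting tuple, run gradient descent on $(P'_i)_i\mapsto\|F-\sum_i(P_i')^m\|^2$.
\item Find the non-multilinear coefficients of the $Q_i$ by linear least squares.
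\end{enumerate}
\end{algorithm}

The algorithm uses $\hat f$ in place of $f$. We write $\hat F$ for the resulting approximation of $F$.

\subsection{Analysis of the algorithm}

For a random variable $W$, write $W\prec w$ if $(\Ex|W|^q)^{1/q}=O(n^\delta w)$ for all fixed $q\ge1$ and $\delta>0$. Then $|W|\le n^\delta w$ except with probability $n^{-\omega(1)}$. The relation is preserved under maxima of polynomially many variables with uniform bounds. A scalar, vector or matrix is \emph{small} if its norm is $\prec n^{-c}$ for some constant $c>0$. Bounds $O(\cdot)$ and $\Theta(\cdot)$ on random quantities are meant to hold except with probability $n^{-\omega(1)}$.

Define vectors $\va_i,\vb_i,\vc_i$ and scalars $\lambda_i$ by
\[
\va_i(A)=\frac{\Xi_i(A)}{\sqrt{N_X}},\qquad
\vb_i(B)=\frac{\Xi_i(B)}{\sqrt{N_Y}},\qquad
\vc_i(C)=\frac{\Xi_i(C)}{\sqrt{N_Z}},\qquad
\lambda_i=\langle g,\vc_i\rangle .
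\]
The analysis rests on two sets of estimates, proved in Appendix \ref{app:random}.

\begin{proposition}[Spectral estimates]\label{prop:spec}\leavevmode
\begin{enumerate}
\item[(a)] The Gram matrices of $(\va_i)_i$ and of $(\vb_i)_i$ equal $\kappa I$ up to small errors. Up to small errors, $\|P_i\|=1$, the norms $\|\vc_i\|$ and $\|P_i^l\|$ for $l\le m$ are positive constants, and $\langle\vc_i,\vc_j\rangle=0$ for $i\ne j$.
\item[(b)] The matrix $\hat\Pi_XM\hat\Pi_Y-\sum_i\lambda_i\va_i\vb_i^T$ is small.
\item[(c)] Up to a small error, $\Cat_t(\va_i)$ is a matrix of rank one and norm $\Theta(1)$ whose column space is spanned by the restriction $P_i|_X$ of $P_i$ to the variables in $X$.
\end{enumerate}
\end{proposition}

\begin{proposition}[Local estimates]\label{prop:loc}
Let $F_i=F-P_i^m$.
\begin{enumerate}
\item[(a)] The maximum of $|\langle F_i,R_1\cdots R_m\rangle|$ over unit vectors $R_1,\dots,R_m\in\cA_t$ is $\prec1$.
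\item[(b)] For $l=0,1,2$, the maximum of $|\langle F_i,P_i^{m-l}R^l\rangle|$ over unit vectors $R\in\cA_t$ is $\prec\sqrt{sN^{l-m}}$.
\item[(c)] For $0\le j\le t$, the map $J_j:(\cA_j)^s\to\cA_{j+d-t}$ given by $(R_i)_i\mapsto\sum_iR_iP_i^{m-1}$ is injective, and all its singular values are $\Theta(1)$.
\end{enumerate}
\end{proposition}

Since $r\le m-2$, all three bounds in Proposition \ref{prop:loc}(b) are $O(n^{-\epsilon/2})$. Since $2r\le m-1$, the bound for $l=1$ satisfies
\begin{equation}\label{eq:key}
\sqrt{sN^{1-m}}=O(n^{-\epsilon}/\sqrt s).
\end{equation}

We also use the perturbation bounds of Weyl and Wedin \cite{Wed72}. A perturbation of norm $\delta$ moves each singular value by at most $\delta$. If the $l$-th and $(l+1)$-st singular values differ by $\Delta$, it moves the projector onto the top $l$ left singular vectors by $O(\delta/\Delta)$.

\subsubsection*{Steps 1--3: A first approximation}

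By Proposition \ref{prop:spec}(a) and the polar decomposition, the matrices with columns $\va_i/\sqrt\kappa$ and $\vb_i/\sqrt\kappa$ are at small distance from matrices with orthonormal columns. So by part (b), $\hat\Pi_XM\hat\Pi_Y/\kappa$ is at small distance from a matrix with singular values $|\lambda_i|$ and with these orthonormal columns as singular vectors. Hence every recorded vector is at small distance from some $\pm\va_i/\sqrt\kappa$.

We claim that every $i$ occurs. Fix the $Q_j$ so that the estimates on the $\vc_j$ hold. Write $g=\lambda_i\vc_i/\|\vc_i\|^2+g'$, where $g'$ is independent of $\lambda_i$. For a large constant $K'$, with probability at least $1/2$ we have $|\langle g',\vc_j\rangle|\le K'\sqrt{\log n}$ for all $j$. Independently, $\lambda_i\ge4K'\sqrt{\log n}$ with probability $n^{-O(1)}$. If both events occur, then $|\lambda_j|\le\lambda_i/2$ for all $j\ne i$, and a vector close to $\pm\va_i/\sqrt\kappa$ is recorded. So polynomially many trials find every $i$, with probability $1-o(1)$. As the $\va_i$ are nearly orthogonal, Step 2 keeps exactly one vector for each $i$.

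We have $\Ex\|P_i-P_i|_X\|^2=O(\nu/n)$, so $P_i-P_i|_X$ is small. By Proposition \ref{prop:spec}(c), Step 3 therefore gives a vector $\tilde P_i$ at small distance from $\pm P_i$. If $m$ is odd, Proposition \ref{prop:loc}(a) and (b) show that $\langle F,\tilde P_i^m\rangle=\pm\|P_i^m\|^2$ up to a small error, with the same sign. So the sign is chosen correctly. If $m$ is even, we replace $Q_i$ by $-Q_i$ where necessary. This changes neither $f$ nor the quantities in Proposition \ref{prop:loc}. Thus, for some constant $c_0\in(0,\epsilon)$,
\begin{equation}\label{eq:init}
\|\tilde P_i-P_i\|\le n^{-c_0}\qquad\text{for all }i.
\end{equation}
For large $K$, the input noise adds only a small error to each matrix used so far. The same is true of computing singular values and vectors to inverse polynomial accuracy. So \eqref{eq:init} is unaffected by both.

\subsubsection*{Steps 4--5: Refinement}

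\begin{fact}\label{fact:gd}
Suppose that $\alpha I\preceq\nabla^2\Phi\preceq\beta I$ on the ball of radius $\rho$ about $P$, where $\alpha>0$, and that $\|\nabla\Phi(P)\|\le\alpha\rho$. From any point of the ball, gradient descent with step $1/\beta$ converges at rate $1-\alpha/\beta$ to a point within $\|\nabla\Phi(P)\|/\alpha$ of $P$.
\end{fact}

Indeed, the update map is $(1-\alpha/\beta)$-Lipschitz on the ball and moves its centre by $\|\nabla\Phi(P)\|/\beta$. So it is a contraction of the ball into itself, and its fixed point is as claimed.

In Step 4, up to an additive constant, the objective is
\[
\Phi(P)=\|P_i^m-P^m\|^2-2\langle F_i,P^m\rangle .
\]
Its first two derivatives at $P_i$ in a direction $R$ are
\[
-2m\langle F_i,P_i^{m-1}R\rangle\qquad\text{and}\qquad
2m^2\|P_i^{m-1}R\|^2-2m(m-1)\langle F_i,P_i^{m-2}R^2\rangle .
\]
By Proposition \ref{prop:loc}(b) and (c), the Hessian at $P_i$ has all eigenvalues $\Theta(1)$. By part (a), the third derivative has norm $\prec1$ on the unit ball about $P_i$. So the Hessian has eigenvalues $\Theta(1)$ throughout the ball of radius $n^{-c_0}$. By \eqref{eq:key}, $\|\nabla\Phi(P_i)\|\prec n^{-\epsilon}/\sqrt s$. For large $K$, adding the noise $\hat F-F$ to $F_i$ preserves these bounds. By \eqref{eq:init} and Fact \ref{fact:gd}, $O(\log n)$ iterations with a constant step size give vectors $P_i'$ with
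\[
\sum_i\|P_i'-P_i\|^2\le n^{-\epsilon}.
\]

For Step 5, let $\Psi(P_1',\dots,P_s')=\sum_i(P_i')^m$, and give $(\cA_t)^s$ the Euclidean norm. The derivative of $\Psi$ at $(P_i)_i$ is $mJ_t$, which has singular values $\Theta(1)$. On the unit ball about $(P_i)_i$, the derivative of order $l\ge2$ in a direction $R=(R_i)_i$ has norm $O(\sum_i\|R_i\|^l)=O(\|R\|^l)$. This bound does not depend on $s$. It follows that $\|\hat F-\Psi\|^2$ has Hessian eigenvalues $\Theta(1)$ on a ball of constant radius about $(P_i)_i$. This ball contains the output of Step 4, and the gradient at its centre has norm $O(\|\hat F-F\|)$. By Fact \ref{fact:gd}, $O(\log(n/\eta))$ iterations determine all the $P_i$ to accuracy $O(\eta n^{-K})$. Both iterations are contractions, so they can be run with $O(\log(n/\eta))$ bits of precision.

\subsubsection*{Step 6: The remaining coefficients}

Every monomial is uniquely a product of a \emph{core} $\omega$, in which each variable that occurs has exponent at least two, and a multilinear monomial in the other variables. We find the coefficients of the $Q_i$ by induction on the degree of the core. The core $1$ has been dealt with.

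Let $\omega\ne1$ be a core of degree at most $t$, with variable set $\Omega$. Write $Q_i=\sum_\beta\beta\,Q_{i,\beta}$, where $\beta$ ranges over monomials in $\Omega$, and $Q_{i,\beta}$ is a polynomial in the other variables. Work modulo the squares of those other variables. The coefficient of $\omega$ in $f$ is
\[
m\sum_iQ_{i,\omega}\,Q_{i,1}^{m-1}\ +\ \text{a polynomial in the $Q_{i,\beta}$ with $\beta$ a proper divisor of $\omega$}.
\]
By induction we know the second term and the $Q_{i,1}$, since they involve only cores of smaller degree. This leaves a linear system for the $Q_{i,\omega}$. Up to scaling, its matrix is $J_{t-\deg\omega}$ for the variables outside $\Omega$. Proposition \ref{prop:loc}(c), with $n-|\Omega|$ variables and a union bound over $\Omega$, shows that it is well conditioned. All the data have size $n^{O(1)}$, so least squares multiplies the error by $n^{O(1)}$. There are at most $t$ rounds. For large $K$ the final error is at most $\eta$, and Theorem \ref{thm:random} follows. \qed

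\section{Conclusion and open problems}\label{sec:open}

For generic inputs we have attained the largest number of summands that the direct sum condition of \cite{GKS20} allows. For Gaussian inputs we have shown that $n^{\Omega(d)}$ summands can be recovered. Several questions remain.
\begin{itemize}
\item \textbf{Generic versus random inputs.} Can a generic sum of $n^{1+\delta}$ cubes of quadratics be decomposed in polynomial time? Can the generic exponent be made $\phi(t)m$ with $\phi(t)\to\infty$?
\item \textbf{Noise in the smoothed setting.} Algorithm \ref{alg:generic} assumes exact evaluations. Is some version of it stable on perturbed worst-case inputs?
\item \textbf{Sums of products.} Do the two theorems extend to homogeneous $\Sigma\Pi\Sigma\Pi^{[t]}$ circuits?
\end{itemize}

\begin{thebibliography}{CGKMS24}\small
\bibitem[AGJ15]{AGJ15} A. Anandkumar, R. Ge, M. Janzamin. Learning overcomplete latent variable models through tensor methods. COLT 2015.
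\bibitem[BBEM90]{BBEM90} B. Beauzamy, E. Bombieri, P. Enflo, H. Montgomery. Products of polynomials in many variables. \emph{J. Number Theory} 36, 1990.
\bibitem[BCMV14]{BCMV14} A. Bhaskara, M. Charikar, A. Moitra, A. Vijayaraghavan. Smoothed analysis of tensor decompositions. STOC 2014.
\bibitem[BHKX22]{BHKX22} M. Bafna, J.-T. Hsieh, P. Kothari, J. Xu. Polynomial-time power-sum decomposition of polynomials. FOCS 2022. arXiv:2208.00122.
\bibitem[CGKMS24]{CGKMS24} P. Chandra, A. Garg, N. Kayal, K. Mittal, T. Sinha. Learning arithmetic formulas in the presence of noise: a general framework and applications to unsupervised learning. ITCS 2024. arXiv:2311.07284.
\bibitem[CGT12]{CGT12} R. Chen, A. Gittens, J. Tropp. The masked sample covariance estimator: an analysis using matrix concentration inequalities. \emph{Information and Inference} 1, 2012.
\bibitem[GHK15]{GHK15} R. Ge, Q. Huang, S. Kakade. Learning mixtures of Gaussians in high dimensions. STOC 2015.
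\bibitem[GKS20]{GKS20} A. Garg, N. Kayal, C. Saha. Learning sums of powers of low-degree polynomials in the non-degenerate case. FOCS 2020. arXiv:2004.06898.
\bibitem[HSSS16]{HSSS16} S. Hopkins, T. Schramm, J. Shi, D. Steurer. Fast spectral algorithms from sum-of-squares proofs: tensor decomposition and planted sparse vectors. STOC 2016.
\bibitem[Jan97]{Jan97} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.
\bibitem[KS01]{KS01} A. Klivans, D. Spielman. Randomness efficient identity testing of multivariate polynomials. STOC 2001.
\bibitem[KST26]{KST26} N. Kaplan, A. Shpilka, Y. Tal. PIT and reconstruction for sums of powers. arXiv:2611.07106.
\bibitem[LRA93]{LRA93} S. Leurgans, R. Ross, R. Abel. A decomposition for three-way arrays. \emph{SIAM J. Matrix Anal. Appl.} 14, 1993.
\bibitem[MSS16]{MSS16} T. Ma, J. Shi, D. Steurer. Polynomial-time tensor decompositions with sum-of-squares. FOCS 2016.
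\bibitem[Nen17]{Nen17} G. Nenashev. A note on Fr\"oberg's conjecture for forms of equal degrees. \emph{C. R. Math.} 355, 2017. arXiv:1512.04324.
\bibitem[Shi16]{Shi16} Y. Shitov. How hard is the tensor rank? Preprint, 2016.
\bibitem[TB23]{TB23} A. Taveira Blomenhofer. Unique powers-of-forms decompositions from simple Gram spectrahedra. arXiv:2305.06860.
\bibitem[TBC24]{TBC} A. Taveira Blomenhofer, A. Casarotti. Nondefectivity of invariant secant varieties. Preprint, 2024.
\bibitem[TBCOM22]{TBCMO} A. Taveira Blomenhofer, A. Casarotti, A. Oneto, M. Micha{\l}ek. Identifiability for mixtures of centered Gaussians and sums of powers of quadratics. arXiv:2204.09356.
\bibitem[Ver12]{Ver12} R. Vershynin. Introduction to the non-asymptotic analysis of random matrices. In \emph{Compressed Sensing}, Cambridge University Press, 2012.
\bibitem[Wal77]{Wal77} A. Walker. An efficient method for generating discrete random variables with general distributions. \emph{ACM Trans. Math. Software} 3, 1977.
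\bibitem[Wed72]{Wed72} P.-\AA. Wedin. Perturbation bounds in connection with singular value decomposition. \emph{BIT} 12, 1972.
\end{thebibliography}

\appendix

\section{Proofs from Section \ref{sec:generic}}\label{app:generic}

\subsection*{Proof of Lemma \ref{lem:nen}}

Write $R_I=\sum_{i\in I}R(\theta_i)$, and let $\rho_l$ be the largest possible dimension of $R_I$ when $|I|=l$. Call a tuple of $\theta$'s \emph{general} if $\dim R_I=\rho_{|I|}$ for every set $I$ of its indices. General tuples form a dense open set. For a general tuple, and $|I|=l$ with $0\notin I$,
\[
\dim\big(R(\theta_0)\cap R_I\big)=r+\rho_l-\rho_{l+1}=:\delta_l .
\]
Thus $0=\delta_0\le\delta_1\le\dots\le r$.

We claim that $0<\delta_l=\delta_{l+1}$ implies $\rho_l=h_p(j)$. Fix a general tuple $(\theta_0,\dots,\theta_{2l})$. For an $l$-set $I\subseteq[2l]$, adding one index to $I$ does not change the space $R(\theta_0)\cap R_I$, because it does not change its dimension. Exchanging indices one at a time, we see that this space is the same for all $l$-sets $I\subseteq[2l]$. In particular,
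\[
0\ne Z:=R(\theta_0)\cap R_{[l]}\subseteq R_{I'},\qquad\text{where }I'=\{l+1,\dots,2l\}.
\]
Now replace $\theta_i$ by $g\theta_i$ for $i\in I'$. The tuple stays general for all $g$ in an open subset of $\mathrm{GL}_p(\K)$. This subset contains the identity, so it is dense. For these $g$ we get $g^{-1}Z\subseteq R_{I'}$. This is a closed condition, so it holds for all $g$. In characteristic zero or greater than $j$, the representation $\K[\y]_j$ is irreducible. Hence $R_{I'}=\K[\y]_j$, which proves the claim.

Suppose that $\delta_{s-1}>0$. For $l\le s+r-2$ we have $\rho_l\le lr<h_p(j)$. By the claim, $\delta_{s-1}<\delta_s<\dots<\delta_{s+r-1}$, so $\delta_{s+r-1}>r$. This is impossible. Therefore $\delta_0=\dots=\delta_{s-1}=0$ and $\rho_s=sr$. \qed

\subsection*{Proof of Lemma \ref{lem:alias}}

We use induction on $k$, the case $k=1$ being trivial. Some group has degree $\alpha\le k\tau/(k+1)<\tau$ in the monomial. One of the other $k$ groups has degree at least $(k\tau-\alpha)/k\ge\tau-\alpha$. Form a factor from the whole part in the first group and a part of degree $\tau-\alpha$ in the second. What remains has degree $(k-1)\tau$ and involves at most $k$ groups. \qed

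\subsection*{Proof of Proposition \ref{prop:par}}

\textbf{Case (a).} We have $D<E$, $D+E=d-k$ and $\gamma:=\gamma(t,m)=kE/(D+E)<k$. If $e=1$, then $k\ge2$ and $D\ge2(t-1)\ge t=E$, a contradiction. So $e\ge2$ and $E\ge2t\ge4$. Also $2k\le2D<D+E$, which gives $p'=o(n)$. Note that $p^E=\Theta(n^\gamma)$.

Let $\cM$ consist of all $\w$-monomials of degree $t-1$, and let $q=\lfloor(n-p-1)/|\cM|\rfloor$. Then $q=\Theta(n/p^{t-1})=\Theta(n^{E/(D+E)})$ and $h_q(k)=\Theta(n^\gamma)$. So \eqref{A1} holds if $c$ is small enough. The right side of \eqref{A2} is $\Theta(p^E)$, while $h_p(D)=o(p^E)$. So \eqref{A2} also holds if $c$ is small enough. The right side of \eqref{A3} is $\Theta(p^{2E-2})$, and its left side is $O(p^E+p^{2t})=o(p^{2E-2})$.

Finally, $p^{2t}\le n^{tk/D}\le n^2$. Hence $B=O(n^k+n^{2\gamma+2})=O(n^{2m-2})$.

\medskip\noindent\textbf{Case (b).} The hypotheses give
\[
n\ge2^{200},\quad 2^t\le n^{0.01},\quad n^{0.4}\le\rho^t\le n^{0.41},\quad
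s\le n^{k/2}\le ns,\quad k\le\min(n^{0.01},\,0.4m+2).
\]
Since $m\ge64$, the last bound gives $e\ge1.3k+0.5$. Hence $J:=\lceil1.3kt\rceil$ satisfies $J\le\min(E-1,2kt)$. Clearly $p+1\le n/2$. We use the inequality $\binom ab\le(3a/b)^b$.

Split $\w$ into $\{z\}$ and $k$ groups of size $3\rho t$. Let $\cM$ consist of the monomials of degree $t-1$ that involve at most two groups. It is generating by Lemma \ref{lem:alias}, and
\[
|\cM|\le k^2\binom{6\rho t+t}{t}\le k^2(32\rho)^t\le k^2n^{0.46}.
\]
Take $q=k\lceil\sqrt n\rceil$. Then $q|\cM|\le2n^{0.99}\le n/2$ and $h_q(k)\ge(q/k)^k\ge n^{k/2}\ge s$. This is \eqref{A1}.

For $1\le l\le3kt$ we have $h_p(l)/h_p(l-1)\ge p/l\ge\rho$. So for every $j\le kt$,
\[
h_p(j)\le\binom{p+kt}{kt}\le(16\rho)^{kt}\le n^{0.45k}
\qquad\text{and}\qquad
\frac{h_p(j+E-1)}{h_p(j)}\ge\rho^J\ge n^{0.52k}\ge8n^{k/2}.
\]
Taking $j=D$ gives \eqref{A2}, and taking $j=t$ gives \eqref{A3}. Finally, $B\le n^k+s^2n^{k/2}\le2(ns)^3$. \qed

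\section{Proofs from Section \ref{sec:random}}\label{app:random}

\subsection*{Probabilistic tools}

For a random scalar or matrix $W$, put $\|W\|_{L^q}=(\Ex\|W\|^q)^{1/q}$.

\begin{fact}[Hypercontractivity, {\cite[Chapter 5]{Jan97}}]\label{fact:hyp}
If $W$ is a polynomial of bounded degree in independent standard Gaussians, then $\|W\|_{L^q}=O(\Ex|W|)$ for every fixed $q$.
\end{fact}

\begin{fact}[Matrix Rosenthal inequalities, {\cite[Theorem A.1]{CGT12}}]\label{fact:ros}
Fix $q\ge2$. Let the $Z_i$ be independent random matrices of a common shape, with $n^{O(1)}$ rows and columns. Then
\[
\Big\|\sum_iZ_iZ_i^T\Big\|_{L^q}\le O(\log n)\Big(\Big\|\sum_i\Ex Z_iZ_i^T\Big\|+\big\|\max_i\|Z_i\|^2\big\|_{L^q}\Big).
\]
If the $Z_i$ have mean zero, then also
\[
\Big\|\sum_iZ_i\Big\|_{L^q}\le O(\log n)\Big(\Big\|\sum_i\Ex Z_iZ_i^T\Big\|^{1/2}+\Big\|\sum_i\Ex Z_i^TZ_i\Big\|^{1/2}+\big\|\max_i\|Z_i\|\big\|_{L^q}\Big).
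\]
\end{fact}

The second inequality is the cited one after symmetrization and Hermitian dilation. We use it in the following form. Suppose that, given $g$, the $u\times v$ matrices $Z_1,\dots,Z_s$ are independent, their entries have mean zero and variance $\prec1/(uv)$, and distinct entries in a common row or column are uncorrelated. Then the conditional means of $Z_iZ_i^T$ and $Z_i^TZ_i$ are diagonal. So if $\|Z_i\|\prec\theta$, then
\begin{equation}\label{eq:sum}
\Big\|\sum_iZ_i\Big\|\prec\sqrt{s/\min(u,v)}+\theta .
\end{equation}

\begin{lemma}\label{lem:gram}
Let $W_1,\dots,W_s$ be matrices of polynomial size with $w$ columns, whose entries are polynomials of bounded degree in the Gaussians. Suppose they are independent and identically distributed given $g$. Suppose that $\|W_i\|\prec1$, that $\Sigma=\Ex[W_iW_i^T\mid g]$ has norm $\prec\tau$, and that $(s+w)\tau\le1$. Then the block matrix with blocks $W_i^TW_j$ for $i\ne j$, and zero diagonal blocks, has norm $\prec\sqrt{(s+w)\tau}$.
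\end{lemma}

\begin{proof}
For $i\ne j$, the conditional mean of $\|W_i^TW_j\|_F^2$ is $\tr\Sigma^2\le\|\Sigma\|\tr\Sigma\prec w\tau$. By Fact \ref{fact:hyp}, $\|W_i^TW_j\|^2\prec w\tau$.

For $I\subseteq[s]$, let $W_I$ consist of the $W_i$ with $i\in I$, placed side by side. Let $I$ and $I'$ be disjoint. We apply the first inequality of Fact \ref{fact:ros} three times, always conditioning on $g$.
\begin{itemize}
\item Taking $Z_j=W_j$ for $j\in I'$ gives $\|W_{I'}\|^2\prec s\tau+1\le2$.
\item For $i\in I$, condition also on $W_i$ and take $Z_j=W_i^TW_j$ for $j\in I'$. This gives $\|W_i^TW_{I'}\|^2\prec(s+w)\tau$.
\item Condition on $W_{I'}$ and take $Z_i=W_{I'}^TW_i$ for $i\in I$. By the previous two bounds, $\|W_{I'}^TW_I\|^2\prec(s+w)\tau$.
\end{itemize}
Halving $[s]$ repeatedly writes the matrix in the lemma as a sum of $O(\log n)$ block diagonal matrices, each block having the norm of some $W_{I'}^TW_I$.
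\end{proof}

Say that a partition \emph{isolates} a set if none of its blocks meets both the set and its complement.

\begin{lemma}\label{lem:cross}
Let $R$ be a $u\times v$ matrix whose rows $A$ and columns $\Lambda$ are sets of bounded size. Suppose that $R_{A\Lambda}=0$ if $A\cap\Lambda\ne\emptyset$, and that otherwise $R_{A\Lambda}=(uv)^{-1/2}\sum_\pi\xi_{i,\pi}$, summed over the $\pi\vdash A\cup\Lambda$ that do not isolate $A$. Suppose that $A,A',\Lambda,\Lambda'$ are pairwise disjoint for all but an $O(1/\nu)$ fraction of the choices of two rows and two columns. Then $\|R\|\prec\nu^{-1/4}$.
\end{lemma}

\begin{proof}
We have
\[
\|R\|^4\le\tr\big((RR^T)^2\big)=\sum_{A,A',\Lambda,\Lambda'} R_{A\Lambda}R_{A'\Lambda}R_{A'\Lambda'}R_{A\Lambda'} .
\]
Each term has mean $O((uv)^{-2})$. Suppose the four sets are pairwise disjoint. Every partition in the first factor has a block meeting both $A$ and $\Lambda$, and this block cannot occur in another factor. So the term has mean zero. The trace therefore has mean $O(1/\nu)$, and Fact \ref{fact:hyp} applies.
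\end{proof}

\subsection*{Proof of Proposition \ref{prop:spec}}

We write $[\va]$ for the matrix with columns $\va_i$, and similarly for other families. Define $\w_i(B,C)=\Xi_i(B\cup C)/\sqrt{N_YN_Z}$.

\medskip\noindent\textbf{Part (a).} Consider any one of the vectors $\va_i,\vb_i,\vc_i,\w_i,P_i^l$, and let $u$ be its dimension. Its entries have mean zero, are uncorrelated, and have a common variance $\Theta(1/u)$. Entries with disjoint index sets are independent. So its squared norm has variance $O(1/\nu)$, and by Fact \ref{fact:hyp} it equals its mean up to a small error. The mean is $\kappa$ for $\va_i$ and $\vb_i$, it is $1$ for $P_i$, and in the other cases it is a positive constant up to $O(1/n)$.

For $i\ne j$ we have $\Ex\langle\vc_i,\vc_j\rangle^2=O(1/N_Z)$, so $\langle\vc_i,\vc_j\rangle$ is small. Lemma \ref{lem:gram} with $w=1$ and $\tau=1/N_Y$ shows that the off-diagonal parts of the Gram matrices of $[\va]$, $[\vb]$ and $[\w]$ are small. This proves (a). It also shows that $[\w]$ has $s$ singular values $\Theta(1)$.

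\medskip\noindent\textbf{Part (b).} Let $\Pi_X$ and $\Pi_Y$ project onto the column spaces of $[\va]$ and $[\vb]$. Sorting the partitions according to whether they isolate $X$ gives
\[
T^X=[\va][\w]^T+\sum_iR_i,
\]
where each $R_i$ is as in Lemma \ref{lem:cross}. By that lemma and \eqref{eq:sum}, $\sum_iR_i$ is small. The first term has rank $s$, and its non-zero singular values are $\Theta(1)$. So $\hat\Pi_X-\Pi_X$ is small. The same argument applies to $\hat\Pi_Y-\Pi_Y$.

Next, sort the partitions of $A\cup B\cup C$ into those that isolate both $X$ and $Y$, only $Y$, only $X$, or neither. This gives
\begin{equation}\label{eq:M}
M=\sum_i\lambda_i\va_i\vb_i^T+[\vu][\vb]^T+[\va][\vv]^T+\sum_iR_i' .
\end{equation}
Here $\vu_i(A)=(N_XN_Z)^{-1/2}\sum_Cg_C\sum_\pi\xi_{i,\pi}$, summed over the $\pi\vdash A\cup C$ that do not isolate $X$. The vector $\vv_i$ is defined in the same way with $Y$ in place of $X$.

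\emph{The middle terms.} Apply Lemma \ref{lem:gram} to the matrices $W_i$ with the two columns $\va_i$ and $\vu_i$. We have $\|W_i\|\prec1$ by Fact \ref{fact:hyp}. The matrix $\Sigma$ is diagonal, with entries $O((1+\|g\|^2/N_Z)/N_X)\prec1/N_X$. The lemma shows that $\|[\vu]\|\prec1$ and that the off-diagonal part of $[\va]^T[\vu]$ is small. For the diagonal, write
\[
\Ex\langle\va_i,\vu_i\rangle^2=\sum_{A,A'}\Ex\big[\va_i(A)\vu_i(A)\va_i(A')\vu_i(A')\big].
\]
Each term is $O(N_X^{-2})$, by H\"older's inequality and Fact \ref{fact:hyp}. A term vanishes if $A\cap A'=\emptyset$, because every partition in $\vu_i(A)$ has a block meeting both $A$ and $Z$, and this block occurs in no other factor. So the sum is $O(1/n)$. Thus $[\va]^T[\vu]$ is small, and by (a) so is $\Pi_X[\vu]$. In the same way, $\|[\vv]\|\prec1$ and $\Pi_Y[\vv]$ is small.

\emph{The last term.} Let $\chi(A,B,C)$ be the sum of the $\xi_{i,\pi}$ over the $\pi\vdash A\cup B\cup C$ that isolate neither $X$ nor $Y$. Then $\Ex\tr((R_i'R_i'^T)^2)$ equals
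\[
\frac1{(N_XN_YN_Z)^2}\sum\Ex[g_{C_1}g_{C_2}g_{C_3}g_{C_4}]\;
\Ex\big[\chi(A,B,C_1)\,\chi(A',B,C_2)\,\chi(A',B',C_3)\,\chi(A,B',C_4)\big].
\]
By Wick's formula, we may sum instead over the three pairings of $C_1,\dots,C_4$ and over values $C,C'$ for the two pairs. This gives $3(N_XN_YN_Z)^2$ terms, each of size $O(1)$. All but an $O(1/\nu)$ fraction of them have $A\cap A'=B\cap B'=C\cap C'=\emptyset$. In such a term, at least one of $C_2,C_4$ is disjoint from $C_1$. Consider a partition in the first factor.
\begin{itemize}
\item If $C_4\cap C_1=\emptyset$, take a block meeting both $A$ and $B\cup C_1$.
\item If $C_2\cap C_1=\emptyset$, take a block meeting both $B$ and $A\cup C_1$.
\end{itemize}
In either case the block occurs in no other factor, so the term vanishes. As in Lemma \ref{lem:cross}, we get $\|R_i'\|\prec\nu^{-1/4}$. By \eqref{eq:sum}, $\sum_iR_i'$ is small.

Since $\lambda_i\prec1$, Equation \eqref{eq:M} now shows that $\|M\|\prec1$ and that $\Pi_XM\Pi_Y-\sum_i\lambda_i\va_i\vb_i^T$ is small. Replacing $\Pi_X,\Pi_Y$ by $\hat\Pi_X,\hat\Pi_Y$ therefore adds only a small error.

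\medskip\noindent\textbf{Part (c).} If $r=1$, then $\Cat_t(\va_i)$ is the single column $\va_i$, which is a multiple of $P_i|_X$. Let $r\ge2$. Only rows $S$ and columns $\Lambda$ contained in $X$ matter. For disjoint $S$ and $\Lambda$, the partitions of $S\cup\Lambda$ that isolate $S$ contribute $N_X^{-1/2}\xi_{i,S}\,\Xi_i(\Lambda)$. Use this expression for all pairs $S,\Lambda\subseteq X$, disjoint or not. It defines a matrix of rank one with the required column space, and its norm is $\Theta(1)$ by the argument in (a). Its entries with $S\cap\Lambda\ne\emptyset$ have total expected square $O(1/n)$, so they form a small matrix. The contribution of the remaining partitions is small by Lemma \ref{lem:cross}. \qed

\subsection*{Proof of Proposition \ref{prop:loc}}

\textbf{Part (a).} We have
\[
\langle F_i,R_1\cdots R_m\rangle=(R_1\cdots R_r)^T\,\Cat_{tr}(F_i)\,(R_{r+1}\cdots R_m),
\]
and both vectors have norm $O(1)$. The matrices $\Cat_{tr}(P_j^m)$, for $j\ne i$, have $\Theta(N^r)$ rows and $\Theta(N^{m-r})$ columns, and their Frobenius norms are $\prec1$. They satisfy the hypotheses of \eqref{eq:sum}. So $\|\Cat_{tr}(F_i)\|\prec\sqrt{s/N^r}+1=O(1)$.

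\medskip\noindent\textbf{Part (b).} The coefficients of $F_i$ are independent of $P_i$. They have mean zero, are uncorrelated, and have variance $O(sN^{-m})$. So each of the $N^l$ coefficients of the multilinear form $\langle F_i,P_i^{m-l}R_1\cdots R_l\rangle$ has second moment $O(sN^{-m})$. Apply Fact \ref{fact:hyp} to the sum of their squares.

\medskip\noindent\textbf{Part (c).} Let $W_i$ be the matrix of multiplication by $H=P_i^{m-1}$ on $\cA_j$. Its norm is $O(\|H\|)=O(1)$, and it has at most $N$ columns. The coefficients of $H$ are uncorrelated, so $\Ex W_iW_i^T$ is diagonal with entries $O(N^{1-m})$. Since $(s+N)N^{1-m}=O(1/N)$, Lemma \ref{lem:gram} shows that $J_j^TJ_j$ is block diagonal up to a small error. It remains to show that $\|W_iR\|=\Omega(\|R\|)$ for all $R\in\cA_j$.

Regard $R$ and $H$ as multilinear forms, and multiply them in $\R[\x]$. Bombieri's inequality \cite{BBEM90} states that
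\[
[RH]\ge\binom{\deg RH}{\deg R}^{-1/2}[R]\,[H],
\qquad\text{where}\quad
\Big[\sum_\alpha a_\alpha\x^\alpha\Big]^2=\sum_\alpha\frac{\alpha!}{|\alpha|!}\,a_\alpha^2 .
\]
In bounded degree, this norm is within constant factors of $\|\cdot\|$. As $\|H\|=\Theta(1)$, the product in $\R[\x]$ has norm $\Omega(\|R\|)$. By the Cauchy--Schwarz inequality, its non-multilinear part has squared norm at most
\[
2^d\sum_AR_A^2\sum_{\Lambda:\,\Lambda\cap A\ne\emptyset}H_\Lambda^2\ \le\ 2^dt\,\|R\|^2\max_{v\in[n]}\sum_{\Lambda\ni v}H_\Lambda^2 .
\]
Each sum in the maximum has mean $O(1/n)$, so the maximum is $\prec1/n$ by Fact \ref{fact:hyp}. Hence the multilinear part of the product, which is $W_iR$, has norm $\Omega(\|R\|)$. \qed

\end{document}
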